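\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,titlesec}
\usepackage[margin=1in]{geometry}
\titleformat{\section}{\normalsize\centering}{\thesection.}{1em}{}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\MP}{\mathrm{MP}}
\newcommand{\SSP}{\mathsf{SSP}}
\newcommand{\ZFC}{\mathsf{ZFC}}
\newcommand{\BMM}{\mathsf{BMM}}
\newcommand{\Coll}{\mathrm{Coll}}
\newcommand{\crit}{\mathrm{crit}}
\newcommand{\cf}{\mathrm{cf}}
\newcommand{\rest}{{\restriction}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\bM}{\mathbb{M}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
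\newcommand{\bR}{\mathbb{R}}

\title{\large\bf THE CONSISTENCY STRENGTH OF THE MAXIMALITY PRINCIPLE\\ FOR STATIONARY SET PRESERVING FORCINGS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the maximality principles $\MP(\omega,\SSP)$ and $\MP(\omega_1,\SSP)$ for stationary set preserving forcings are both equiconsistent with the scheme ``Ord is Woodin''. This answers a question of Ikegami and Trang, who obtained these principles from a proper class of strongly compact cardinals. We also force Bounded Martin's Maximum from an inaccessible limit of strong cardinals. In particular, Bounded Martin's Maximum does not imply that there is an inner model with a Woodin cardinal.
\end{abstract}

\section{INTRODUCTION}

\begin{definition}[\cite{Ham}]
$\SSP$ is the class of posets that preserve all stationary subsets of $\omega_1$. A statement is \textbf{necessary} if every poset in $\SSP$ forces it, and \textbf{forcibly necessary} if some poset in $\SSP$ forces it to be necessary. For $\kappa\in\{\omega,\omega_1\}$, the scheme $\MP(\kappa,\SSP)$ says that every forcibly necessary statement $\phi(A)$ with $A\subseteq\kappa$ is true.
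\end{definition}

\begin{definition}
\begin{enumerate}
\item Let $\A$ be a class. A cardinal $\mu$ is \textbf{$\A$-strong} if for every $\theta$ there is an extender embedding $j:V\to M$ with $\crit(j)=\mu$, $j(\mu)>\theta$, $V_\theta\subseteq M$ and $j(\A\cap V_\mu)\cap V_\theta=\A\cap V_\theta$.
\item \textbf{Ord is Woodin} is the scheme asserting, for each class $\A$ definable from parameters, that there is an $\A$-strong cardinal. It implies that there are arbitrarily large ones.
\item A cardinal $\kappa$ is \textbf{reflecting} if $V_\kappa\prec V$. This is a scheme in a constant for $\kappa$.
\end{enumerate}
\end{definition}

Ikegami and Trang \cite[Theorem 1.6]{IT} force $\MP(\omega_1,\SSP)$ from a reflecting inaccessible cardinal and a proper class of strongly compact cardinals. They show that $\MP(\omega,\SSP)$ implies that every set has a sharp. Moreover $\MP(\omega_1,\SSP)$ implies Bounded Martin's Maximum ($\BMM$), which by Schindler \cite{Sch} puts every set in an inner model with a strong cardinal. To our knowledge these bounds have not been improved. More recently, Gappo and Lietz \cite{GL} calibrated fragments of the maximality principles for iterable classes of posets, and separated $\mathsf{MM}^{++}$ from the $\Sigma_2$ fragment for $\SSP$.

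Question 5.2 of \cite{IT} asks for the exact strength of the two principles. The answer is as follows.

\begin{theorem}\label{main}
The following theories are equiconsistent.
\begin{enumerate}[(1)]
\item $\ZFC+\MP(\omega_1,\SSP)$.
\item $\ZFC+\MP(\omega,\SSP)$.
\item $\ZFC+{}$Ord is Woodin.
\end{enumerate}
\end{theorem}

If $\delta$ is Woodin, then $V_\delta$ satisfies (3). So all three theories are strictly weaker than one Woodin cardinal. The two directions of the theorem take the following forms.

\begin{theorem}\label{upper}
Suppose that Ord is Woodin and that there is a reflecting inaccessible cardinal. Then some poset in $\SSP$ forces $\MP(\omega_1,\SSP)$.
\end{theorem}

\begin{theorem}\label{lower}
Suppose that $\MP(\omega,\SSP)$ holds and that there is no inner model with a Woodin cardinal. Then Ord is Woodin in the core model $K$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}]
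Clearly (1) implies (2). By Theorem \ref{lower}, the consistency of (2) gives that of (3). Assume (3), and let $\A$ be the class of $\alpha$ with $V_\alpha\prec_{\Sigma_n}V$. An $\A$-strong cardinal is inaccessible and is a limit point of $\A$, so it belongs to $\A$. By compactness, if (3) is consistent then so is the hypothesis of Theorem \ref{upper}.
\end{proof}

Recall that $\BMM^{++}$ says that $(H_{\omega_2},\in,\mathrm{NS}_{\omega_1})$ is $\Sigma_1$-elementary in the corresponding structure of every $\SSP$ extension. It implies $\BMM$ and follows from $\MP(\omega_1,\SSP)$. The best previous upper bound we know for either bounded axiom is Woodin's \cite[Theorem 10.99]{W}. It uses a model of determinacy, hence infinitely many Woodin cardinals.

\begin{theorem}\label{bmm}
If there is an inaccessible limit of strong cardinals, then some poset in $\SSP$ forces $\BMM^{++}$.
\end{theorem}

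Whether $\BMM$ implies $\Delta^1_2$-determinacy is listed as open by Zoble \cite{Z}.

\begin{corollary}
If $\ZFC+\MP(\omega_1,\SSP)$ is consistent, then it does not prove that there is an inner model with a Woodin cardinal. Hence neither it nor $\ZFC+\BMM^{++}$ proves $\Delta^1_2$-determinacy or the existence of a precipitous ideal on $\omega_1$.
\end{corollary}

\begin{proof}
By Theorem \ref{main}, such an inner model implies the consistency of $\ZFC+\MP(\omega_1,\SSP)$. Apply the second incompleteness theorem. Such an inner model follows from $\Delta^1_2$-determinacy \cite{KW}, and also from $\BMM$ together with a precipitous ideal on $\omega_1$ \cite{CS}.
\end{proof}

Thus the precipitous ideal cannot be omitted from the derivation of projective determinacy in \cite[Theorem 1.16]{IT}.

Theorems \ref{upper}, \ref{bmm} and \ref{lower} are proved in Sections \ref{sec:upper}, \ref{sec:bmm} and \ref{sec:lower}, respectively. Section \ref{sec:open} contains some questions.

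\section{UPPER-BOUND CONSISTENCY STRENGTH}\label{sec:upper}

Posets in $\SSP$ cannot in general be iterated. In \cite{IT}, strongly compact cardinals are used to make them semiproper. We instead let a Prikry-type product choose each iterand from a measure one set. The chosen posets need not be semiproper, but they will be semiproper for enough countable models.

Lemma \ref{capture} adapts the end-extension arguments of \cite{FMS} and of Shelah's proof of saturation from a Woodin cardinal. The product is that of Magidor \cite{Mag}; see also Fuchs \cite{Fu}. The fusion in Claim \ref{fusion} is Shelah's \cite{She}, in the form given by Donder and U.~Fuchs \cite{UF,VAS}.

Fix an inaccessible $\kappa$, a much larger regular $\chi$, and a well-ordering of $H_\chi$ for forming hulls. A \textbf{nice name} for a poset $\bQ$ is a map from a maximal antichain of $\bQ$ into $\omega_1$, regarded as a name for an ordinal. For $Y\prec H_\chi$ containing $\bQ$, we say that $\bQ$ is \textbf{$Y$-semiproper} if every $p\in Y\cap\bQ$ has an extension forcing $Y[G]\cap\omega_1=Y\cap\omega_1$. For sets $X$ and $i$, let $X\langle i\rangle$ be the set of values $f(i)$ of functions $f\in X$.

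\begin{definition}
Let $\vec\bQ=\langle\bQ_i\mid i\in I\rangle\in V_\kappa$ be a family of posets. An ultrafilter $U$ on $I$ is \textbf{semiproper for $\vec\bQ$} if for every countable $X\prec H_\chi$ containing $\vec\bQ$ and $U$, the following holds for $U$-almost all $i$:
\begin{itemize}
\item[$(*)_{X,i}$] every $p\in\bQ_i\cap X\langle i\rangle$ has an extension forcing $\tau\in X$ for all nice $\bQ_i$-names $\tau\in X\langle i\rangle$.
\end{itemize}
\end{definition}

\begin{lemma}\label{capture}
Let $j:V\to M$ have critical point $\mu<\kappa$. Let $I\subseteq V_\mu$, let $\bQ_i\in V_\mu$ for $i\in I$, and let $a\in j(I)$. Suppose that forcing over $V$ with $\bQ=j(\vec\bQ)(a)$ preserves all stationary subsets of $[V_{\mu+1}]^\omega$. Then $U=\{B\subseteq I\mid a\in j(B)\}$ is semiproper for $\vec\bQ$.
\end{lemma}

\begin{proof}
For $f:I\to V_\mu$ put $f^*=j(f)(a)$, and note that $f\in V_{\mu+1}$. Call $Y\in[V_{\mu+1}]^\omega$ \emph{good} if, whenever $f\in Y$ and $f^*\in\bQ$, some $q\le f^*$ forces $g^*\in Y$ for all $g\in Y$ such that $g^*$ is a nice name. The assertions about $\bQ$ used here are absolute between $M$ and $V$, and $j(Y)=j[Y]$. So $Y$ is good if and only if $(*)_{Y,i}$ holds for $U$-almost all $i$. It is enough to find a club of good sets. Indeed, by elementarity any $X$ as in the definition then contains such a club, and $(*)_{X,i}$ depends only on $X\cap V_{\mu+1}$.

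Suppose there is no such club. By pressing down, a single $f$ witnesses the failure for a stationary set $S$ of $Y$'s. Let $G\subseteq\bQ$ be $V$-generic with $f^*\in G$. In $V[G]$, the set $S$ is stationary, so some $Y\in S$ is closed under the partial map $g\mapsto(g^*)^G\in\omega_1$. A condition $q\le f^*$ forces this, contradicting $Y\in S$.
\end{proof}

We apply the lemma to posets $\Coll(\omega_1,V_{\mu+1})*\dot\bP$ with $\dot\bP$ forced to be in $\SSP$. These satisfy its hypothesis. The collapse is proper, and it turns each stationary subset of $[V_{\mu+1}]^\omega$ into a stationary subset of $\omega_1$, which $\dot\bP$ preserves.

Next we describe the product. Suppose we are given $\langle\mu_\eta,I_\eta,U_\eta\mid\eta<\kappa\rangle$ such that:
\begin{itemize}
\item[(A1)] the $\mu_\eta<\kappa$ are increasing inaccessible cardinals, $U_\eta$ is a $\mu_\eta$-complete ultrafilter on $I_\eta\in V_\kappa$, and $\langle I_\xi\mid\xi<\eta\rangle\in V_{\mu_\eta}$.
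\end{itemize}
For an interval $J\subseteq\kappa$, a condition in $\bM_J$ is a function $p$ on $J$ with $p(\eta)\in U_\eta$, except at finitely many $\eta$, where $p(\eta)$ is a singleton subset of $I_\eta$. The order is coordinatewise inclusion. An extension is \textbf{direct} if it has no new exceptional coordinates. Fewer than $\mu_{\min J}$ direct extensions of a condition always have a common direct extension. We write $\bM_\eta$ for $\bM_{[0,\eta)}$, and identify a generic for $\bM_\kappa$ with a function $H\in\prod_{\eta<\kappa}I_\eta$.

\begin{lemma}\label{prikry}
Let $J=[\alpha,\beta)$, let $p\in\bM_J$, and let $\tau$ be an $\bM_J$-name.
\begin{enumerate}[(a)]
\item If $\tau$ names an element of a ground model set of size ${<}\mu_\alpha$, then a direct extension of $p$ decides $\tau$.
\item If $\tau$ names an ordinal below $\kappa$, then a direct extension of $p$ forces $\tau<\xi$ for some $\xi<\kappa$.
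\end{enumerate}
Consequently $V[H]$ and $V[H\rest\alpha]$ have the same sets of rank ${<}\mu_\alpha$, and $\kappa$ is inaccessible in $V[H]$.
\end{lemma}

\begin{proof}
Let $D$ be the dense open set of conditions that decide, respectively bound, $\tau$. For a finite function $t$ choosing elements $t(\eta)\in p(\eta)\in U_\eta$, let $p^t$ result from replacing each such $p(\eta)$ by $\{t(\eta)\}$. Call $t$ \emph{good} if $p^t$ has a direct extension in $D$.

Suppose that $\eta$ is above the domain of $t$, and that $t\cup\{(\eta,i)\}$ is good for $U_\eta$-almost all $i$, with witness $q_i$. On a set $B\in U_\eta$, the restriction $q_i\rest\eta$ is constant, and so is the decided value in case (a). Let $q$ be this constant below $\eta$, let $q(\eta)=B$, and let $q(\xi)=\bigcap_{i\in B}q_i(\xi)$ for $\xi>\eta$. The $q_i$ with $i\in B$ are predense below $q$. So $q\in D$, using $|I_\eta|<\kappa$ in case (b). Thus $t$ is good.

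Suppose that $\emptyset$ is not good. There are fewer than $\mu_\eta$ functions $t$ with domain below $\eta$. So we can shrink each $p(\eta)\in U_\eta$ so that, for $i$ in the new set, adding $(\eta,i)$ to such a $t$ never turns a bad $t$ into a good one. By induction on $|t|$, no $t$ drawn from the new condition is good. This contradicts the density of $D$.

By (a), (b) and the closure of direct extension, $\bM_{[\alpha,\kappa)}$ adds no sets of rank ${<}\mu_\alpha$ and forces $\cf(\kappa)\ge\mu_\alpha$. The consequences follow, since $\bM_\kappa=\bM_{[\alpha,\kappa)}\times\bM_\alpha$ and $|\bM_\alpha|<\mu_\alpha$.
\end{proof}

\begin{definition}
An \textbf{admissible iteration} consists of a sequence satisfying (A1), together with $\bM_\eta$-names $\dot\bB_\eta$ for complete Boolean algebras ($\eta\le\kappa$), such that the following hold for $\bR_\eta=\bM_\eta*\dot\bB_\eta$.
\begin{itemize}
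\item[(A2)] For $\eta<\kappa$ we have $\bR_\eta\in V_{\mu_\eta}$. Each $i\in I_\eta$ is an $\bR_\eta$-name for a poset in $\SSP$ that forces $|\bB_\eta|\le\omega_1$.
\item[(A3)] $\bR_\eta$ forces that the ultrafilter generated by $U_\eta$ is semiproper for the family of posets named by $I_\eta$.
\item[(A4)] $\bB_0$ is trivial, $\bB_{\eta+1}$ is the completion of the two-step iteration of $\bB_\eta$ and the poset named by $H(\eta)$, and revised countable support limits are taken at limit stages.
\end{itemize}
\end{definition}

By Lemma \ref{prikry}, $\langle\bB_\eta\mid\eta\le\kappa\rangle$ is also a revised countable support iteration in $V[H]$. We use the limit of \cite{UF,VAS}. At a limit $\gamma$, it is the completion of the set of threads that are eventually constant or have a coordinate forcing $\cf(\gamma)=\omega$. We need two standard properties of its quotients by a generic $G_\eta\subseteq\bB_\eta$, where $\eta<\gamma$.
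\begin{itemize}
\item[(R1)] If $\cf(\gamma)=\omega$ in $V[H][G_\eta]$, then $\bB_\gamma/G_\eta$ is the completion of the inverse limit of the $\bB_\xi/G_\eta$, $\xi<\gamma$.
\item[(R2)] If all these $\bB_\xi/G_\eta$ force $\cf(\gamma)>\omega$, then their direct limit is dense in $\bB_\gamma/G_\eta$.
\end{itemize}
Given generics, put $g_\eta=(H\rest\eta)*G_\eta$ and $W_\eta=V[g_\eta]$.

\begin{theorem}\label{iteration}
For every admissible iteration:
\begin{enumerate}[(a)]
\item if $\alpha\le\beta\le\kappa$, then every stationary subset of $\omega_1^V$ in $W_\alpha$ is stationary in $W_\beta$;
\item every subset of $\omega_1$ in $W_\kappa$ lies in some $W_\alpha$ with $\alpha<\kappa$.
\end{enumerate}
\end{theorem}

\begin{proof}
Throughout, $\omega_1$ means $\omega_1^V$. We prove (a) by induction on $\beta$; note that it includes the preservation of $\omega_1$. Successor steps follow from (A2).

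Let $\beta$ be a limit. Suppose that $(r,\dot b)\in\bR_\beta$ forces that $\dot S\in W_\alpha$ is stationary there and is disjoint from a club $\dot C\subseteq\omega_1$, where $\alpha<\beta$. By the induction hypothesis, we may increase $\alpha$ so that $r$ has no exceptional coordinates in $[\alpha,\beta)$.

Take $N\prec H_\chi$ of size $\omega_1$, with $\omega_1\subseteq N$, containing the iteration and all the objects just named. For $\alpha\le\eta<\kappa$ let $N_\eta$ be the hull of $N\cup(\eta+1)$. Let $\mathcal X_\eta$ be the set of countable $X\prec N_\eta$ in $V$ that contain $\eta$ and the iteration. Then $N_\eta$, $\mathcal X_\eta$ and $\bR_\eta$ have size ${<}\mu_\eta$. By (A3) we can choose $m(\eta)\in U_\eta$ such that:
\begin{enumerate}[(i)]
\item $m(\eta)$ is contained in every member of $U_\eta\cap N_\eta$;
\item $\bR_\eta$ forces $(*)_{X[\dot g_\eta],i}$ for all $X\in\mathcal X_\eta$ and $i\in m(\eta)$.
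\end{enumerate}
Let $H$ be $\bM_\kappa$-generic below $(r\rest\alpha)\cup m$. By (i), this condition extends $r$.

Given $G_\eta$ generic over $V[H]$, with $\alpha\le\eta<\beta$, a \emph{model at $\eta$} is a set $Y=X[H][G_\eta]$ with $X\in\mathcal X_\eta$. If $Y$ is a model at $\eta$ and $\gamma\in Y\cap(\eta,\beta)$, then $Y[G_\gamma]$ is a model at $\gamma$. This is witnessed by the hull of $X\cup\{\gamma\}$.

\begin{claim}\label{step}
Let $Y=X[H][G_\eta]$ be a model at $\eta$, and let $\bQ$ be the poset named by $H(\eta)$. Then $Y\cap\omega_1=X[g_\eta]\cap\omega_1$, and $\bQ$ is $Y$-semiproper.
\end{claim}

\begin{proof}
By (ii), it suffices to show that each $y\in Y$ that is a condition in $\bQ$ or a nice $\bQ$-name belongs to $X[g_\eta]\langle H(\eta)\rangle$. For the first assertion, apply $(*)$ to constant nice names.

Fix $\rho\in X\cap\mu_{\eta+1}$ such that all conditions and nice names of the posets named by $I_\eta$ have $\bR_\eta$-names in $V_\rho$. View $V[H][G_\eta]$ as $V[H\rest(\eta,\kappa)][g_\eta]$. From a name for $y$ in $X$ we obtain a sequence $\langle\sigma_i\mid i\in I_\eta\rangle\in X$ of $\bM_{(\eta,\kappa)}$-names for elements of $V_\rho$, such that $\sigma_{H(\eta)}$ evaluates to an $\bR_\eta$-name for $y$.

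By Lemma \ref{prikry} and $|I_\eta|<\mu_{\eta+1}$, some direct extension $p\in X$ of the trivial condition decides every $\sigma_i$, say as $s_i$. By (i), $m(\xi)\subseteq p(\xi)$ for all $\xi>\eta$, so $p$ is in the generic. Hence $y=f(H(\eta))$, where $f\in X[g_\eta]$ is the function $i\mapsto s_i^{g_\eta}$.
\end{proof}

\begin{claim}\label{fusion}
If $Y$ is a model at $\eta$ and $\gamma\in Y\cap(\eta,\beta]$, then $\bB_\gamma/G_\eta$ is $Y$-semiproper.
\end{claim}

\begin{proof}
We induct on $\gamma$, for all $\eta$ and $Y$ at once. Suppose $\xi\in Y\cap(\eta,\gamma)$. By the induction hypothesis and the usual two-step argument, it suffices to prove the claim for the models $Y[G_\xi]$ at $\xi$. Together with Claim \ref{step}, this handles successor $\gamma$.

Let $\gamma$ be a limit. If $\cf^{V[H]}(\gamma)\le|\bB_\xi|$ for some $\xi<\gamma$, there is such a $\xi\ge\eta$ in $Y$, and we replace $\eta$ by $\xi+1$. By (A2), we may thus assume that in $V[H][G_\eta]$ the cofinality of $\gamma$ is $\omega$, or is $\omega_1$, or is uncountable and exceeds $|\bB_\xi|$ for all $\xi<\gamma$. In the last two cases (R2) applies, since $\omega_1$ is preserved at stages below $\beta$.

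Put $\delta=Y\cap\omega_1$ and $\bar\gamma=\sup(Y\cap\gamma)$. If $\xi\in Y\cap(\eta,\gamma)$ and $Y[G_\xi]\cap\omega_1=\delta$, then $\sup(Y[G_\xi]\cap\gamma)=\bar\gamma$. In the first two cases this follows from a cofinal map in $Y$. In the third it follows from the size of $\bB_\xi$.

Fix $\eta=\gamma_0<\gamma_1<\cdots$ in $Y$ cofinal in $\bar\gamma$, and write $Y_n=Y[G_{\gamma_n}]$. Let $\langle\tau_n\mid n<\omega\rangle$ list the nice $\bB_\gamma/G_\eta$-names in $Y$, and let $p\in Y$ be a condition. We choose $q_n\in\bB_{\gamma_n}/G_\eta$, with $q_{n+1}$ projecting to $q_n$, and $\bB_{\gamma_n}/G_\eta$-names $\dot p_n$ for conditions in $\bB_\gamma/G_\eta$. We require $q_n$ to force:
\begin{itemize}
\item $Y_n\cap\omega_1=\delta$ and $\dot p_n\in Y_n$;
\item $\dot p_n\le\dot p_{n-1}$, where $\dot p_{-1}=p$, and $\dot p_n$ decides $\tau_n$;
\item the projection of $\dot p_n$ to stage $\gamma_n$ is in $G_{\gamma_n}$;
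\item $\dot p_n$ lies in the dense limit given by (R1) or (R2).
\end{itemize}
Start with $q_0=1$. Elementarity of $Y_n$ gives $\dot p_n$. The induction hypothesis, applied to $Y_n$ and the projection of $\dot p_n$ to stage $\gamma_{n+1}$, gives $q_{n+1}$.

By (R1) at $\bar\gamma$, the $q_n$ have a nonzero infimum $q$. It forces every projection of $\dot p_n$ to a stage below $\bar\gamma$ into the generic. Hence it forces $\dot p_n$ into the generic. In the first case this is because $\bar\gamma=\gamma$ and $\dot p_n$ is a thread. In the other cases it is because $\dot p_n$ comes from a stage in $Y_n\cap\gamma\subseteq\bar\gamma$. So $q\le p$, and $q$ forces $\tau_n\in Y_n\cap\omega_1=\delta$ for all $n$.
\end{proof}

Now let $G_\alpha$ be generic over $V[H]$ and contain the projection of $b=\dot b^H$. Then $S=\dot S^{g_\alpha}$ is stationary in $W_\alpha$. In $V$, write $N$ as the union of a continuous chain of countable elementary submodels $X_\delta$ containing our parameters. Pick $\delta\in S$ with $X_\delta[g_\alpha]\cap\omega_1=\delta$, and let $Y=X_\delta[H][G_\alpha]$. By the two claims, $G_\alpha$ extends to a generic $G_\beta\ni b$ with $Y[G_\beta]\cap\omega_1=\delta$. The club named by $\dot C$ belongs to $Y[G_\beta]$, so it contains $\delta$. This contradiction proves (a).

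For (b), work in $V[H]$. There $\kappa$ is inaccessible and $|\bB_\alpha|<\kappa$ for $\alpha<\kappa$. By (a) and (R2), direct limits are taken at $\kappa$ and at all points of cofinality $\omega_1$. So $\bB_\kappa$ is $\kappa$-c.c., and each subset of $\omega_1$ has a $\bB_\alpha$-name of rank ${<}\mu_\alpha$ for some $\alpha<\kappa$. This name lies in $V[H\rest\alpha]$ by Lemma \ref{prikry}.
\end{proof}

In particular, $W_\kappa$ is an extension of each $W_\alpha$ by a poset in $\SSP$. To see this, restrict the quotient forcing to a condition forcing the conclusion of (a).

\begin{proof}[Proof of Theorem \ref{upper}]
Let $\kappa$ be inaccessible and reflecting. We build an admissible iteration, with bookkeeping as in \cite{Ham,IT}. At stage $\eta$ we are handed a formula $\phi$ and an $\bR_\eta$-name $\dot A$ for a subset of $\omega_1$. Every formula, paired with every such name in $V_\kappa$ from any stage, is handed to us at some later stage.

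Let $\psi(A)$ say: ``$\phi(A)$ is necessary or is not forcibly necessary''. Provably, some poset in $\SSP$ forces $\psi(A)$. Work in $V_\kappa$. Let $\A$ be the class of $\bR_\eta$-names for posets that are as in (A2) and force $\psi(\dot A)$. Let $\mu=\mu_\eta$ be an $\A$-strong cardinal, large enough for (A1) and (A2). Such a $\mu$ exists for each standard $\phi$. Should it fail to exist for a nonstandard $\phi$, replace $\phi$ by a tautology.

Let $\dot\bQ$ be an $\bR_\eta$-name for $\Coll(\omega_1,V_{\mu+1})*\dot\bP$, where $\dot\bP$ names a poset in $\SSP$ forcing $\psi(\dot A)$. Then $\dot\bQ\in\A$. Take $j$ witnessing $\A$-strength beyond the rank of $\dot\bQ$. It is given by an extender, so it acts on all of $V$. Put
\[
I_\eta=\A\cap V_\mu,\qquad U_\eta=\{B\subseteq I_\eta\mid\dot\bQ\in j(B)\}.
\]
Since $\dot\bQ\in j(I_\eta)$, this is a $\mu$-complete ultrafilter. Since $\bR_\eta\in V_\mu$, the embedding $j$ lifts to $W_\eta$, and $U_\eta$ generates the ultrafilter derived from the lift with seed $\dot\bQ$. Lemma \ref{capture}, applied in $W_\eta$, gives (A3). This completes the construction.

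Suppose that $A\subseteq\omega_1$ and that $\phi(A)$ is forcibly necessary in $W_\kappa$. By Theorem \ref{iteration}(b), $\phi$ and a name for $A$ were treated at some stage $\eta$. As $H(\eta)\in\A$ and $V_\kappa\prec V$, the statement $\psi(A)$ holds in $W_{\eta+1}$. Since $W_\kappa$ is an $\SSP$ extension of $W_{\eta+1}$, the statement $\phi(A)$ is forcibly necessary in $W_{\eta+1}$. It is therefore necessary there, and so it holds in $W_\kappa$.
\end{proof}

\section{BOUNDED FORCING AXIOMS}\label{sec:bmm}

For $\Sigma_1$ statements, the class $\A$ above can be replaced by a local one, and strong cardinals suffice.

\begin{proof}[Proof of Theorem \ref{bmm}]
Let $\kappa$ be an inaccessible limit of strong cardinals. Use the same bookkeeping, where $\phi(A)$ now ranges over $\Sigma_1$ statements about $(H_{\omega_2},\in,\mathrm{NS}_{\omega_1})$. Such statements persist to $\SSP$ extensions.

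At stage $\eta$, take a large enough strong cardinal $\mu=\mu_\eta<\kappa$. Let $e$ be the Boolean value, for $\bR_\eta$, of the statement ``after $\Coll(\omega_1,V_{\mu+1})$, some poset in $\SSP$ forces $\phi(\dot A)$''. By homogeneity, this statement does not depend on the generic for the collapse. Let $\dot\bQ$ name $\Coll(\omega_1,V_{\mu+1})*\dot\bP$, where $\dot\bP$ is such a poset if there is one, and is trivial otherwise.

Let $I$ be the set of names $i\in V_\mu$ that are as in (A2) and such that $e$ forces that $i$ forces $\phi(\dot A)$. These conditions can be checked in any rank initial segment well above the name. So if $j:V\to M$ is sufficiently strong with critical point $\mu$, then $\dot\bQ\in j(I)$. Let $U$ be the derived ultrafilter on $I$.

For $i\in I$, let $i'$ name the same poset as $i$ if $e$ is in the generic, and $\Coll(\omega_1,V_{\mu+1})$ otherwise. Let $I_\eta=\{i'\mid i\in I\}$, and let $U_\eta$ be the image of $U$. Below $e$, (A3) follows from Lemma \ref{capture}. Below $\neg e$, it holds because the posets are $\sigma$-closed and the ultrafilter is countably complete. So the iteration is admissible.

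Suppose that some poset in $\SSP$ forces $\phi(A)$ over $W_\kappa$, and let $\eta$ be a stage treating $\phi$ and $A$. Then some poset in $\SSP$ forces $\phi(A)$ over $W_{\eta+1}$. If $e$ were not in the generic, $W_{\eta+1}$ would be a $\Coll(\omega_1,V_{\mu+1})$-extension of $W_\eta$ with no such poset. So $e$ is in the generic. Hence $\phi(A)$ holds in $W_{\eta+1}$, and therefore in $W_\kappa$.
\end{proof}

\section{LOWER-BOUND CONSISTENCY STRENGTH}\label{sec:lower}

Assume throughout this section that there is no inner model with a Woodin cardinal. By Jensen and Steel \cite{JS}, the core model $K$ exists and has the following properties.
\begin{itemize}
\item $K$ is an iterable proper class premouse satisfying $\ZFC$. Its levels have unique iteration strategies.
\item The definition of $K$ gives the same model in every set generic extension.
\item $(\lambda^+)^K=\lambda^+$ for every singular cardinal $\lambda$.
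\end{itemize}
We use the basic theory of premice, copying, comparison and the Dodd--Jensen lemma from \cite{MiS,St}. For a premouse $M$, let $o(M)$ be its height and $M|\gamma$ its passive level of height $\gamma$. The supremum of the generators of $F$, taken to be at least $\crit(F)^+$, is $\nu(F)$. If $\lambda$ is the largest cardinal of $M$, then $(\lambda^+)^M$ means $o(M)$.

The plan of forcing infinitely many objects that cannot coexist comes from Schindler \cite{Sch}. The way we extract strength from a cofinal branch goes back to Martin and Steel \cite{MaS}. Applying one extender to several premice at once is the idea behind the bicephali of \cite{MiS} and Schlutzenberg's generalizations \cite{Schl}.

For a class of ordinals $A$, say that $F$ \textbf{reflects $A$ up to $\theta$} if $\mu=\crit(F)<\theta\le\nu(F)$ and $i_F(A\cap\mu)\cap\theta=A\cap\theta$.

Suppose that an instance of ``Ord is Woodin'' fails in $K$. Minimize the parameter in the canonical well-ordering of $K$, and use that well-ordering to code the class by ordinals. This gives a class $A$ of ordinals, definable in $K$ without parameters, with the following property. For every $\mu$ there is a least $h(\mu)>\mu$ such that no total extender on the $K$-sequence with critical point $\mu$ reflects $A$ up to $h(\mu)$. Let $C$ be the club class of limit cardinals $\lambda$ of $K$ such that $\sup h[\xi]<\lambda$ for all $\xi<\lambda$. Then $C$ is the same in all generic extensions.

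\begin{definition}
For a cardinal $\lambda$ of $K$, put $K_\lambda=K|(\lambda^+)^K$. Let $S_\lambda$ be the set of countable $Z\prec K_\lambda$ for which there is a countable $Z'\prec K_\lambda$ with
\[
Z\subsetneq Z'\qquad\text{and}\qquad Z\cap(K|\lambda)=Z'\cap(K|\lambda).
\]
We call $\lambda$ \textbf{marked} if $K_\lambda$ is the union of a continuous increasing $\omega_1$-chain of members of $S_\lambda$.
\end{definition}

Every level of $K_\lambda$ that belongs to $Z$ is the range of a function on $\lambda$ that belongs to $Z$. So for $Z$ and $Z'$ as above, the transitive collapse of $Z$ is a proper level of the transitive collapse of $Z'$. Marked ordinals are below $\omega_2$, and they stay marked in $\SSP$ extensions.

\begin{lemma}\label{many}
$\MP(\omega,\SSP)$ implies that infinitely many members of $C$ are marked.
\end{lemma}

\begin{proof}
Let $\lambda\in C$ be a singular cardinal, so that $|K_\lambda|=\lambda^+$. We check that $S_\lambda$ is projective stationary. Let $T\subseteq\omega_1$ be stationary, and let $f:K_\lambda^{<\omega}\to K_\lambda$ incorporate Skolem functions. Take a set $M\supseteq K|\lambda$ of size $\lambda$ closed under $f$. Take a countable $Z'\not\subseteq M$ closed under $f$ with $Z'\cap\omega_1\in T$. Then $Z=Z'\cap M$ is in $S_\lambda$, is closed under $f$, and satisfies $Z\cap\omega_1\in T$.

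By \cite{FJ}, shooting a continuous $\omega_1$-chain through a projective stationary set is in $\SSP$. This forcing marks $\lambda$, which was not marked before. So if exactly $n<\omega$ members of $C$ were marked, then ``more than $n$ members of $C$ are marked'' would be forcibly necessary and false.
\end{proof}

Theorem \ref{lower} follows from Lemma \ref{many} and the next lemma, which does not use the maximality principle.

\begin{lemma}\label{few}
Only finitely many members of $C$ are marked.
\end{lemma}

\begin{proof}
Suppose that $\nu_0<\nu_1<\cdots$ are marked members of $C$, with supremum $\delta$. Take a countable $X$, elementary in a large $H_\chi$, containing this sequence, the witnessing chains, $K_\delta$ and $A\cap\delta$. Then $X\cap K_{\nu_n}$ lies on the $n$-th chain, so it is in $S_{\nu_n}$. Let $Z_n'$ witness this.

Let $\pi_n:N_n\to K_{\nu_n}$ invert the transitive collapse of $Z'_n$. Let $\pi_\omega:N_\omega\to K_\delta$ invert that of $X\cap K_\delta$. Put $\lambda_n=\pi_n^{-1}(\nu_n)$ and $\bar A=\pi_\omega^{-1}(A\cap\delta)$. For $n<m\le\omega$:
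\begin{equation}\label{config}
N_m|(\lambda_n^+)^{N_m}\text{ is a proper level of }N_n,\text{ and }\pi_m,\pi_n\text{ agree on it.}
\end{equation}
Let $W=K|(\delta^{++})^K$. The $N_m$ and $W$ are passive models of $\ZFC^-$. So they are sound, and their ultrapower maps are fully elementary.

\medskip\noindent\underline{The comparison.}
We construct padded trees $\T$ on $W$ and $\U$ on $\langle N_m\mid m\le\omega\rangle$. The tree $\T$ is an ordinary normal tree, with models $M_\xi$. If the branch of $\U$ to $\xi$ drops, its model at $\xi$ is a single premouse $S_\xi$. Otherwise it is a \emph{tuple} $\langle N^\xi_m\mid k_\xi\le m\le\omega\rangle$, with branch embeddings $i^m_\xi:N_m\to N^\xi_m$. We start with $k_0=0$. For $k_\xi\le n<\omega$ put $\lambda_n^\xi=\sup i^n_\xi[\lambda_n]$. We maintain, for $k_\xi\le n<m\le\omega$:
\begin{equation}\label{agree}
\begin{gathered}
N_n^\xi|\lambda_n^\xi=N_m^\xi|\lambda_n^\xi,\quad \lambda_n^\xi\text{ is a limit cardinal in both models,}\\
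\text{and }i^n_\xi,\ i^m_\xi\text{ agree on }N_n|\lambda_n.
\end{gathered}
\end{equation}

Say that component $n<\omega$ is \emph{absorbed} at $\xi$ if $N_n^\xi$ and $M_\xi$ agree below $((\lambda_n^\xi)^+)^{N_n^\xi}$. Each tuple carries a \emph{pointer}, which is set to $k_\xi$ when the tuple is formed. While $\U$ is padded, the pointer keeps its position, and we take suprema at limits. At the start of each stage, we advance the pointer to the first component, at or after its position, that is not absorbed. If there is none, we advance it to $\omega$. Let $S_\xi$ be the component at the pointer.

We stop if one of $S_\xi$, $M_\xi$ is an initial segment of the other. Otherwise let $\ell_\xi$ index their least disagreement. Each side uses its extender with index $\ell_\xi$ if it has one, and is padded if not.

Suppose $\U$ uses $F$, and let $\zeta$ be the predecessor given by the usual rules. If the branch to $\zeta$ has dropped, or if applying $F$ to $S_\zeta$ requires a drop, we form a single premouse from $S_\zeta$ as usual. Otherwise the new tuple consists of $\mathrm{Ult}(N^\zeta_m,F)$ for $m=\omega$ and for those $m\in[k_\zeta,\omega)$ with $\crit(F)<\lambda_m^\zeta$. At a limit stage we take direct limits of the components that survive along the chosen branch.

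We make three observations about these rules.

First, suppose the pointer at $\zeta$ is $n<\omega$. Then $\ell_\zeta<((\lambda_n^\zeta)^+)^{S_\zeta}$, so an extender with critical point ${\ge}\lambda_n^\zeta$ applied at $\zeta$ causes a drop. Thus, when there is no drop, $S_\zeta$ is among the components to which $F$ is applied, and all of these have the same subsets of $\crit(F)$. Also, a component is discarded without a drop only after the pointer has passed it. Property \eqref{agree} persists, because the two components have the same functions from $\crit(F)$ into proper levels of $N_n^\zeta|\lambda_n^\zeta$.

Second, when the pointer passes $n$ at stage $\xi$, all earlier $\ell_\zeta$ are below $\lambda_n^\xi$. This is clear for the indices used before the tuple was formed, which lie below $\lambda^\xi_{k_\xi}$. For those used while the pointer was below $n$, it follows by induction on $n$. Any remaining index was used on $\T$ alone, so it is a successor cardinal of $M_\xi$. It lies below $((\lambda_n^\xi)^+)^{N_n^\xi}$, so by absorption it lies below $\lambda_n^\xi$. By \eqref{agree}, advancing the pointer therefore preserves all agreement obtained so far. So the $\ell_\xi$ increase, and the $S_\xi$ and $M_\xi$ have the usual agreement properties of models in a comparison.

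Third, the maps $\pi_m$ copy $\U$ to a normal tree on $W$. At a tuple, each component is embedded into a proper level of the same model of the copied tree. The maps on components $n<m$ agree on $N_n^\xi|\lambda_n^\xi$; initially this is \eqref{config}. An extender is copied by the map on $S_\xi$. When it is applied to a tuple, the maps on all the components involved agree on the subsets of its critical point. So the shift lemma applies to each of them, and it preserves their agreement. We choose branches for $\U$ by applying the strategy of $W$ to the copied tree. Hence all models of $\U$ are wellfounded.

The initial segment condition now shows, as usual, that no extender used in $\T$ is compatible with one used in $\U$. The usual reflection argument then shows that the process stops. Here we use that $k_\xi$ is eventually constant along a non-dropping branch of uncountable regular length. Incompatibility also shows, as usual, that the two main branches do not both drop.

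Let $M_\infty$ and $S_\infty$ be the last models, and suppose $M_\infty\trianglelefteq S_\infty$. If the main branch of $\T$ drops, then $M_\infty$ is unsound. So $M_\infty=S_\infty$ and both branches drop, which is impossible. If it does not drop, the copy map embeds $M_\infty$, and hence $W$, into a proper initial segment of an iterate of $W$. This contradicts the Dodd--Jensen lemma. So $S_\infty$ is a proper initial segment of $M_\infty$.

It follows that $S_\infty$ is sound, so the main branch of $\U$ does not drop. The final pointer is $\omega$, since a component $n<\omega$ that is an initial segment of $M_\infty$ is absorbed. Write $P=S_\infty$, and let $i:N_\omega\to P$ be the branch embedding.

\medskip\noindent\underline{The absorbed components.}
For $n<\omega$, consider the last tuple on the main branch of $\U$ that has an $n$-th component. Let $\xi_n$ be the stage at which its pointer passes $n$. Put $\lambda_n^*=\lambda_n^{\xi_n}$, and let $N_n^*$ be $N_n^{\xi_n}$ cut off at its successor of $\lambda_n^*$. All later extenders on the main branch have critical point ${\ge}\lambda_n^*$. We have:
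\begin{enumerate}[(a)]
\item $\lambda_n^*=\sup i[\lambda_n]$ is a limit cardinal of $P$, and $P|\lambda_n^*=N_n^*|\lambda_n^*$;
\item $\ell_\xi<\lambda_n^*$ for $\xi<\xi_n$, and $\ell_\xi>\lambda_n^*$ for $\xi\ge\xi_n$;
\item $N_n^*$ is a level of $M_{\xi_n}$, and its largest cardinal is $\lambda_n^*$;
\item $((\lambda_n^*)^+)^P<o(N_n^*)$.
\end{enumerate}
Only (d) needs further argument. Write $i^n$ and $i^\omega$ for the embeddings at stage $\xi_n$. A subset of $\lambda_n^*$ in $P$ belongs to $N_\omega^{\xi_n}$. So it has the form $i^\omega(f)(a)\cap\lambda_n^*$, where $a\in[\lambda_n^*]^{<\omega}$, and $f\in N_\omega|(\lambda_n^+)^{N_\omega}$ maps some $[\mu]^{|a|}$ with $\mu<\lambda_n$ to subsets of $\lambda_n$. By \eqref{agree}, applied to the bounded parts of $f$, this set equals $i^n(f)(a)\cap\lambda_n^*$. By \eqref{config}, a single function $e\in N_n$ with domain $\lambda_n$ enumerates all these $f$. Using $i^n(e)\rest\lambda_n^*$, the model $N_n^{\xi_n}$ covers $\wp(\lambda_n^*)\cap P$ by a family of size $\lambda_n^*$. This gives (d).

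Put $\xi_\omega=\sup_n\xi_n$ and $\delta^*=\sup_n\lambda_n^*$.

\medskip\noindent\underline{Case 1.} For some $n$, the tree $\T$ uses no extender at the stages in $[\xi_n,\xi_\omega)$.

By (c), the $N_m^*$ with $m\ge n$ are levels of one premouse. The ordinal $((\lambda_m^*)^+)^P$ is a cardinal of $N_{m+1}^*$ by (a). It is collapsed in $N_m^*$ by (d). Hence $o(N_{m+1}^*)<o(N_m^*)$ for all $m\ge n$, which is impossible.

\medskip\noindent\underline{Case 2.} Otherwise.

Let $c$ be the branch of $\T$ leading to $M=M_{\xi_\omega}$. By (a)--(c), $M|\delta^*=P|\delta^*$. The indices of the extenders used on $c$ are cardinals of $M$ cofinal in $\delta^*$. The set $A^*=i(\bar A)\cap\delta^*$ belongs to $P$, hence to $M_\infty$. It therefore belongs to $M$, since all extenders used from stage $\xi_\omega$ on have index above $\delta^*$.

Choose $\beta\in c$ beyond all drops on $c$, with $A^*$ in the range of the embedding from $M_\beta$ to $M$. Fix $n$ with $\xi_n>\beta$. Let $E$ be the first extender on $c$ that was chosen at a stage ${\ge}\xi_n$, and let $\mu=\crit(E)$.

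Suppose $\mu\ge\lambda_n^*$. By (b), $E$ is applied to $M_{\xi_n}$, and there is no drop. So every subset of $\lambda_n^*$ in $M_{\xi_n}$ belongs to $M$, and hence to $M|\delta^*=P|\delta^*$. This contradicts (c) and (d).

Thus $\mu<\lambda_n^*\le\nu(E)$. The branch embedding from the model to which $E$ is applied has critical point $\mu$. The embedding from the resulting ultrapower has critical point ${\ge}\nu(E)$. Both have $A^*$ in their range. Hence $E$ reflects $A^*$ up to $\lambda_n^*$.

Since $\nu_n\in C$ and $\pi_\omega$ is elementary, we can choose $\xi$ and a cardinal $\theta$ of $N_\omega$ such that $\mu<i(\xi)$, $(\xi^+)^{N_\omega}<\theta<\lambda_n$, and no total extender on the $N_\omega$-sequence with critical point below $\xi$ reflects $\bar A$ up to $\theta$. By elementarity of $i$, no total extender on the $P$-sequence with critical point $\mu$ reflects $A^*$ up to $i(\theta)$.

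However, $i(\theta)$ is a cardinal below $\lambda_n^*$. By the initial segment condition, the trivial completion of $E\rest i(\theta)$ is on the sequence of the model from which $E$ was taken, with index below $\lambda_n^*$. So it is a total extender on the $P$-sequence, and it reflects $A^*$ up to $i(\theta)$. This contradiction proves the lemma, and with it Theorem \ref{lower}.
\end{proof}

\section{OPEN PROBLEMS AND QUESTIONS}\label{sec:open}

Theorem \ref{bmm} and \cite{Sch} place $\BMM$ between one strong cardinal and an inaccessible limit of strong cardinals. The argument of Section \ref{sec:lower} does not close this gap, because being marked refers to $K$ and need not be $\Sigma_1$ over $H_{\omega_2}$.

\begin{question}
What is the exact consistency strength of $\BMM$, and of $\BMM^{++}$?
\end{question}

Both halves of Theorem \ref{main} treat one formula at a time, but we have not matched the complexities.

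\begin{question}
For $n\ge2$, which fragment of ``Ord is Woodin'' is equiconsistent with the restriction of $\MP(\omega_1,\SSP)$ to $\Sigma_n$ formulas?
\end{question}

\end{document}
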